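\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]

\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Si}{Si}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[The isodiametric problem and the Hausdorff measure]{On the isodiametric problem and the Hausdorff measure in sub-Riemannian geometry}
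\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We solve the isodiametric problem in all Heisenberg groups: among the sets with a given Carnot--Carath\'eodory diameter, the Euclidean convex hull of a metric ball has the largest volume. No symmetry or regularity is assumed. This gives the exact value of the Hausdorff measure.

As an application, we show that the Hausdorff measure of a contact sub-Riemannian manifold has a locally Lipschitz density which, in every odd dimension from five on, need not be $C^1$. The corresponding sub-Laplacian can thus have a discontinuous drift. It is nevertheless essentially self-adjoint on complete manifolds.
\end{abstract}

\maketitle

\section{Introduction}

The volume of a Riemannian manifold, and with it the Laplace--Beltrami operator, can be recovered from the distance: up to a known constant, it is the Hausdorff measure. The constant is known because Euclidean balls have the largest volume among sets of given diameter. In sub-Riemannian geometry balls lose this property. The simplest case is the \emph{Heisenberg group} $\He^n$, that is $\C^n\times\R$ with the product
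\begin{equation}\label{eq:law}
(x,z)\cdot(x',z')=\big(x+x',\,z+z'+\tfrac12\omega(x,x')\big),\qquad \omega(x,x')=\la Jx,x'\ra,
\end{equation}
where $J$ is multiplication by $i$ and $\la\cdot,\cdot\ra$ is the real scalar product. We endow it with the Lebesgue measure $|\cdot|$ and with the Carnot--Carath\'eodory distance $d$, whose Hausdorff dimension is $Q=2n+2$. The unit ball has a dimple at each pole, and filling the dimples does not increase its diameter.

The isodiametric problem in Carnot groups was studied by Rigot \cite{Rigot}. She proved that maximizers exist, that in $\He^n$ they are not balls, and that finding their volume is equivalent to computing the Hausdorff measure $\Ha^Q$. Leonardi, Rigot and Vittone \cite{LRV} proved Lipschitz regularity of maximizers in $\He^n$, and solved the problem among rotationally invariant sets. In that class a maximizer of diameter $2$ is
\[
E_0=\text{the Euclidean convex hull of the closed unit ball of }(\He^n,d).
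\]
The unrestricted problem was left open in \cite{LRV} and, to our knowledge, has remained so for every $n$. Our main result is its solution.

\begin{theorem}\label{t:a}
Let $n\geq1$. Every bounded measurable set $E\subset\He^n$ satisfies
\begin{equation}\label{eq:main}
|E|\leq |E_0|\left(\frac{\diam E}{2}\right)^{2n+2},
\end{equation}
with equality for $E_0$. If $E$ is a compact set of diameter $2$ for which equality holds then, after a left translation, $E$ coincides with $E_0$ on $\{|x|>2/\pi\}$ up to a null set, and almost every vertical section of $E$ over $\{|x|<2/\pi\}$ is a segment of length $1/\pi$.
\end{theorem}

\begin{rmk}
Maximizers are not unique, since the flat part of $E_0$ can be slightly bent \cite{LRV}. The constant in \eqref{eq:main} is
\[
|E_0|=\frac{\pi^n}{n!}\int_0^\pi\left(\frac{2\sin(\vp/2)}{\vp}\right)^{2n}\frac{2\sin\vp-\vp-\vp\cos\vp}{\vp^3}\,d\vp .
\]
For $n=1$ it equals $\frac{\pi}{6}\Si(\pi)-\frac16+\frac{2}{3\pi^2}=0.8705\ldots$, where $\Si$ is the sine integral.
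\end{rmk}

Our motivation comes from intrinsic sub-Laplacians. A measure $\mu$ on a sub-Riemannian manifold defines the operator $\Delta_\mu=\dive_\mu\circ\nabla$, and on an equiregular manifold the natural choices for $\mu$ are Popp's measure and the Hausdorff measure. Montgomery \cite{Montgomery} asked how they are related. Agrachev, Barilari and Boscain \cite{ABB} answered for the \emph{spherical} Hausdorff measure, and proved that in corank one its density is $C^3$, though not always $C^5$. For $\Ha^Q$ itself, Ghezzi and Jean \cite{GJ} expressed the density through the isodiametric constants of the tangent groups, which were unknown. In their study of essential self-adjointness, Franceschi, Prandi and Rizzi \cite{FPR} worked with Popp's measure, observing that the Hausdorff measure was not known to be even $C^1$. Theorem~\ref{t:a} allows us to settle this point.

\begin{theorem}\label{t:b}
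On every contact sub-Riemannian manifold, the density of $\Ha^Q$ with respect to a smooth measure is locally Lipschitz in coordinates. For every $n\geq2$ there is a compact, real-analytic, contact sub-Riemannian manifold of dimension $2n+1$ on which this density fails to be differentiable along a hypersurface.
\end{theorem}

\begin{cor}\label{c:c}
On a complete contact sub-Riemannian manifold $N$, the Hausdorff sub-Laplacian with domain $C_c^\infty(N)$ is essentially self-adjoint in $L^2(N,\Ha^Q)$. In general it does not map $C^\infty_c(N)$ to continuous functions.
\end{cor}

\begin{rmk}
Five is the smallest possible dimension in Theorem~\ref{t:b}. On an equiregular manifold of dimension at most four all tangent groups are isometric \cite{ABB}, so that $\Ha^Q$ is smooth by \cite{GJ}. We do not address the regularity of the spherical measure in higher corank.
\end{rmk}

The main obstacle in Theorem~\ref{t:a} is that the ball is not convex, so the usual symmetrization argument does not control the diameter. We instead bound $|E|$ by the cost of transporting the projection of $E$ onto itself. For $E_0$ the best transport rotates each sphere $\{|x|=r\}$ by an angle depending on $r$. We conjugate this rotation by a Brenier map, and absorb the error terms in the deficit of the arithmetic--geometric mean inequality. For $n=1$ this suffices, thanks to a positivity property of the symplectic area. For $n\geq2$ it gives an estimate on a central region, with a loss proportional to the excess of its moment of inertia. The Blaschke--Santal\'o inequality yields a larger gain on the remaining shell.

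The use of the Brenier map and of its deficit comes from transport proofs of Euclidean inequalities, see e.g.\ \cite{CE,FMP}. Lemma~\ref{l:area} is modelled on Gaussian covariance inequalities for convex functions \cite{Hu}, and Lemma~\ref{l:layer} is inspired by the functional and transport forms of Santal\'o's inequality \cite{FM,Lehec,Fathi}. A solution of the isoperimetric problem in $\He^n$, whose extremals are different, has recently been announced in \cite{CKL1,CKL2}. It is not used here.

\subsection{Structure of the paper}
Section~\ref{s:prel} describes the diameter constraint and the set $E_0$. Section~\ref{s:transport} contains the transport estimates. Theorem~\ref{t:a} is proved in Section~\ref{s:main}, and Theorem~\ref{t:b} and Corollary~\ref{c:c} in Section~\ref{s:appl}.

\section{Preliminaries on the Heisenberg group}\label{s:prel}

We set $m=2n$ and identify $\C^n$ with $\R^m$. The closed Euclidean ball of radius $r$ centered at $0$ is $B_r$, and $B=B_1$. The average over $\partial B_r$ is denoted by $\av_r$.

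\subsection{The metric ball}
A curve $(x(t),z(t))$ is horizontal if $\dot z=\frac12\omega(x,\dot x)$, and its length is the Euclidean length of $x(t)$. Geodesics project to circular arcs in complex lines. The closed ball of radius $2$ centered at the identity is $\{|x|\leq2,\ |z|\leq\Phi(|x|)\}$, where
\[
\Phi(\ell)=\frac{\vp-\sin\vp\cos\vp}{\vp^2}\qquad\text{for}\quad \ell=\frac{2\sin\vp}{\vp},\quad\vp\in[0,\pi].
\]
See \cite[Sec.\ 2.2]{LRV}, where the vertical coordinate is scaled differently. Let $\nu=\sin\vp-\vp\cos\vp$. Since $d\ell/d\vp=-2\nu/\vp^2$, we have
\begin{equation}\label{eq:derivatives}
\Phi'(\ell)=-\frac{\cos\vp}{\vp},\qquad \Phi''(\ell)=-\frac{\vp\sin\vp+\cos\vp}{2\nu},\qquad \Phi'''(\ell)=-\frac{\vp^4}{4\nu^3}\leq-\frac25 .
\end{equation}
For the last inequality, use $0<\nu\leq\vp^2/2$ if $\vp^2\leq5$, and $\nu\leq\sqrt{1+\vp^2}$ otherwise. Moreover $d\Phi/d(\ell^2)=-\frac14\cot\vp$. Thus $\Phi$ is a concave function of $\ell^2$, and
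\begin{equation}\label{eq:parabola}
\Phi(s)\leq\frac1\vp-\frac{\cot\vp}{4}\,s^2,\qquad\forall s\in[0,2],\quad\forall\vp\in(0,\pi).
\end{equation}

\subsection{The diameter constraint}
Until the end of Section~\ref{s:main}, $E$ is a compact set with $|E|>0$ and $\diam E\leq2$. Its projection $D\subset\R^m$ has Euclidean diameter at most $2$. For $x\in D$, let $z^+(x)$ and $z^-(x)$ be the largest and the smallest $z$ with $(x,z)\in E$. We set $H=z^+-z^-$ on $D$ and $H=0$ elsewhere, so that $|E|\leq\int H$. By \eqref{eq:law},
\begin{equation}\label{eq:constraint}
z^+(x)-z^-(y)\leq c(x,y):=\Phi(|x-y|)-\tfrac12\omega(x,y),\qquad\forall x,y\in D.
\end{equation}
Conversely, \eqref{eq:constraint} implies $\diam E\leq2$. A left translation of $E$ translates $D$ and $H$.

\subsection{The model set}
We have $E_0=\{|x|\leq1,\ |z|\leq h(|x|)/2\}$. Here $h=1/\pi$ on $[0,r_0]$, with $r_0=2/\pi$, while on $[r_0,1]$
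\begin{equation}\label{eq:param}
h(r)=\frac{\vp-\sin\vp}{\vp^2}\qquad\text{for}\quad r=\frac{2\sin(\vp/2)}{\vp},\qquad\text{and we set}\quad\theta=\pi-\vp.
\end{equation}
Through \eqref{eq:param} we regard $r$, $\vp$, $\theta$ and $\ell=2\sin\vp/\vp=2r\sin(\theta/2)$ as functions of each other. Both $r$ and $\ell$ increase with $\theta$. We put $\theta=0$ for $r\leq r_0$, and write $h(x)=h(|x|)$. One computes
\begin{equation}\label{eq:hprime}
h'(r)=-r\tan\frac\theta2\quad\text{on }[0,1),\qquad\quad h(r)=\frac1\vp-\frac{r^2}{2}\cot\frac\vp2\quad\text{on }[r_0,1).
\end{equation}
The value $\theta=\pi/2$ corresponds to $r_1=\sqrt2\,r_0$ and to $h_1=h(r_1)=(\frac\pi2-1)r_0^2$. The map
\[
Rx=e^{i\theta(|x|)}x
\]
rotates each sphere, hence preserves the Lebesgue measure, and satisfies $c(x,Rx)=h(x)$.

The next lemma contains the fact, proved in \cite{LRV}, that $\diam E_0=2$.

\begin{lemma}\label{l:model}
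The function $\Gamma(x,y)=c(x,y)-\frac12(h(x)+h(y))$ is non-negative on $B\times B$. If $\Gamma(x,y)=0$ and $x\neq y$, then $|x|,|y|>r_0$ and $y\in\C x$.
\end{lemma}

\begin{proof}
On the diagonal $\Gamma=1/\pi-h\geq0$. Let $(x,y)$ be a minimum point with $x\neq y$. We show that $|x|,|y|>r_0$ and $y\in\C x$. This is clear if $|x-y|=2$. Otherwise both points are interior, as $h'(r)\to-\infty$ for $r\to1$. With $\lambda=\Phi'(|x-y|)/|x-y|$, the vanishing of $\nabla\Gamma$ reads
\[
(\lambda-\tfrac i2)y=\lambda x-\tfrac12\nabla h(x),\qquad(\lambda+\tfrac i2)x=\lambda y-\tfrac12\nabla h(y).
\]
Hence $y\in\C x$. If, say, $|x|\leq r_0$, the first equation gives $|y|\leq|x|$. Then both gradients vanish and $x=y=0$, which is excluded. Thus $|x|,|y|>r_0$. Now $(x,h(x)/2)$ and $(y,-h(y)/2)$ lie in the unit ball of $\He^n$, and \eqref{eq:constraint} for that ball gives $\Gamma(x,y)\geq0$.
\end{proof}

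\section{Transport estimates}\label{s:transport}

\subsection{Expansion of the cost}
Fix $\varrho\in(r_0,1]$. For a positive definite symmetric matrix $A$ with eigenvalues $\lambda_j$, set
\[
F(A)=\tr A-m-\log\det A=\sum_jf(\lambda_j),\qquad f(\lambda)=\lambda-1-\log\lambda\geq0.
\]

\begin{definition}
Let $K>0$. A map $T:B_\varrho\to\R^m$ is \emph{$K$-admissible} if it is the gradient of a smooth convex function, $\det DT\geq K$, and its image has diameter at most $2$.
\end{definition}

\begin{lemma}\label{l:brenier}
Let $V$ be continuous on $\R^m$ and let $W\geq0$. Assume that, for all $K>0$ and all $K$-admissible maps $T$,
\begin{equation}\label{eq:goal}
\int_{B_\varrho}\big(c(Tx,TRx)-V(Tx)\big)\,dx\leq(1-\log K)W.
\end{equation}
Then every Borel set $S\subseteq D$ with $K=|S|/|B_\varrho|>0$ satisfies
\[
\int_S(H-V)\leq K(1-\log K)W\leq W.
\]
\end{lemma}

\begin{proof}
By \cite{Brenier,McCann} there is a convex function $\psi$ whose gradient $T$ pushes $K\,dx|_{B_\varrho}$ to $dx|_S$, and whose Alexandrov Hessian has determinant $K$ a.e.\ in $B_\varrho$. As $R$ preserves the measure, \eqref{eq:constraint} gives
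\[
\int_SH=K\int_{B_\varrho}\big(z^+(Tx)-z^-(TRx)\big)\,dx\leq K\int_{B_\varrho}c(Tx,TRx)\,dx.
\]
It remains to prove \eqref{eq:goal} for this $T$. Let $T_\varepsilon(x)=(T*\eta_\varepsilon)((1-\varepsilon)x)$, with $\eta_\varepsilon$ a mollifier supported in $B_{\varepsilon\varrho/2}$. Its values lie in the convex hull of $D$. The distributional Hessian of $\psi$ dominates the Alexandrov one and $\det^{1/m}$ is concave, so $T_\varepsilon$ is $(1-\varepsilon)^mK$-admissible. Since $T_\varepsilon\to T$ a.e., we conclude by dominated convergence.
\end{proof}

From now on $T$ is $K$-admissible, $v(x)=Tx-x$, $A=DT$, and $F$ stands for $F(A(x))$. Since $\dive v\geq F+\log K$, every continuous $b\in W^{1,1}(B_\varrho)$ which is non-negative and vanishes on $\partial B_\varrho$ satisfies
\begin{equation}\label{eq:parts}
\int_{B_\varrho}\big(b+\la\nabla b,v\ra\big)\leq(1-\log K)\int_{B_\varrho}b-\int_{B_\varrho}bF.
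\end{equation}
The last term will absorb all the errors.

For $r_0<|x|<\varrho$ write $Rx-x=\ell e$, with $|e|=1$, and $w=TRx-Tx$. Given $\beta\in\R$, let $\Phi_\beta(s)=\Phi(s)-\beta s^2/4$ and
\[
p_\beta=\Phi_\beta'(\ell)=\frac{\cos\theta-\beta\sin\theta}{\vp},\qquad Y_\beta(s)=\Phi_\beta(s)-\Phi_\beta(\ell)-p_\beta(s-\ell).
\]
We define the \emph{chord term} and the \emph{area term} by
\begin{align*}
\mathcal C_\beta(x)&=p_\beta\big(|w|-\la w,e\ra\big)+Y_\beta(|w|),\\
\mathcal A_\beta(x)&=\tfrac\beta4|v(Rx)-v(x)|^2-\tfrac12\omega(v(x),v(Rx)).
\end{align*}
Then $c(Tx,TRx)-h(x)-\mathcal C_\beta(x)-\mathcal A_\beta(x)$ equals
\[
\tfrac12\cot\theta\,\la v(Rx)-v(x),Rx-x\ra-\tfrac12\omega(v(x),Rx)-\tfrac12\omega(x,v(Rx)).
\]
The average of this expression over $\partial B_r$ is $\big((1-\cos\theta)\cot\theta-\sin\theta\big)\av_r\la v,x\ra$, which is $\av_r\la\nabla h,v\ra$ by \eqref{eq:hprime}. On $B_{r_0}$ we have $c(Tx,TRx)=1/\pi=h$. Therefore
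\begin{equation}\label{eq:expansion}
\int_{B_\varrho}c(Tx,TRx)\,dx=\int_{B_\varrho}\big(h+\la\nabla h,v\ra\big)+\int_{B_\varrho\setminus B_{r_0}}(\mathcal C_\beta+\mathcal A_\beta).
\end{equation}

\subsection{The chord term}
The function $F$ grows only linearly in $A$, so a second order expansion would not be enough. Set $k(\alpha)=(1+\sin^2\alpha)/\cos\alpha$.

\begin{lemma}\label{l:path}
Let $\gamma:[-L,L]\to B_\varrho$ be a piecewise smooth path from $x$ to $Rx$, with $\dot\gamma(t)=e^{i\alpha(t)}e$, where $\alpha$ is odd and $|\alpha|\leq\pi/4$. Then
\[
|w|-\la w,e\ra\leq\frac12\int_{-L}^Lk(\alpha(t))\,F(A(\gamma(t)))\,dt.
\]
\end{lemma}

\begin{proof}
We may assume $w\neq0$. Let $\xi=w/|w|-e$ and $\tau=\dot\gamma$, so that the left hand side is $\int\la A\tau,\xi\ra\,dt$. Write $A\tau=a\tau+\eta$, with $a>0$ and $\eta\perp\tau$. If $A'$ is the Schur complement of $a$, then
\[
F(A)=f(a)+|\eta|^2/a+F(A')\geq f(a)+|\eta|^2/a.
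\]
Set $k=k(\alpha)$ and $G=\big((k-\la\xi,\tau\ra)^2-|\xi|^2\big)/k^2$. By Young's inequality
\[
\la A\tau,\xi\ra\leq\frac{k|\eta|^2}{2a}+a\Big(\la\xi,\tau\ra+\frac{|\xi|^2-\la\xi,\tau\ra^2}{2k}\Big)=\frac k2\Big(\frac{|\eta|^2}{a}+a(1-G)\Big).
\]
If $G>0$ then $a(1-G)\leq f(a)-\log G$, and so $\la A\tau,\xi\ra\leq\frac k2(F-\log G)$. It is thus enough to prove that $G(\pm t)>0$ and $G(t)G(-t)\geq1$.

Let $\mu=|\xi|$. Since $|\xi+e|=1$, we have $\la\xi,e\ra=-\mu^2/2$. Hence $k-\la\xi,\tau(\pm t)\ra=X\mp Z$, where $X=k+\frac12\mu^2\cos\alpha$ and $Z^2\leq(\mu^2-\mu^4/4)\sin^2\alpha$. The definition of $k$ gives $X^2-Z^2-\mu^2\geq k^2+\mu^4/4$. Moreover $k^2-8\sin^2\alpha=(1-3\sin^2\alpha)^2/\cos^2\alpha\geq0$. Therefore
\[
k^4G(t)G(-t)=(X^2-Z^2-\mu^2)^2-4Z^2\mu^2\geq k^4+\mu^4\big(\tfrac12k^2-4\sin^2\alpha\big)\geq k^4.
\]
These inequalities also imply $X>|Z|+\mu$, whence $G(\pm t)>0$.
\end{proof}

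Let $\theta\leq\pi/2$ and take for $\gamma$ the arc $\{e^{it}x:0\leq t\leq\theta\}$. Since
\[
\int_0^{\theta/2}k(\alpha)\,d\alpha=\int_0^{\sin(\theta/2)}\frac{1+s^2}{1-s^2}\,ds\leq\sin\frac\theta2\Big(1+\frac23\tan^2\frac\theta2\Big),
\]
we obtain
\begin{equation}\label{eq:arc}
\av_r\big(|w|-\la w,e\ra\big)\leq\kappa(\theta)\av_rF,\qquad\kappa(\theta)=\frac{(5+\cos\theta)\sin\theta}{3(1+\cos\theta)\,\vp}.
\end{equation}
The function $\kappa$ is increasing on $[0,\pi/2]$. The remainder $Y_\beta$ can be positive, since $\Phi$ is not concave near $0$, but it is small. Let $\epsilon(\theta)=0.021$ for $\theta<0.7$, and $\epsilon(\theta)=0$ otherwise.

\begin{lemma}\label{l:remainder}
If $\beta\geq-0.12$, then $\av_rY_\beta(|w|)\leq\epsilon(\theta)\av_rF$.
\end{lemma}

\begin{proof}
As $Y_\beta$ decreases with $\beta$, we take $\beta=-0.12$. By \eqref{eq:derivatives}, $\Phi_\beta''$ is decreasing and $\Phi_\beta''(s)\leq0.22-0.4s$. By Taylor's formula, $Y_\beta(s)/(s-\ell)^2$ decreases in both $s$ and $\ell$, and it is at most $(1.65-2\ell-s)/15$. Moreover
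\[
\vp^2Y_\beta(0)=\sin\theta\cos\theta+0.12\sin^2\theta-\theta+\theta^2/\pi.
\]
At $\theta=0.7$ this equals $-0.0015\ldots$ Hence $Y_\beta\leq0$ for $\theta\geq0.7$.

Let $\theta<0.7$. Then $\vp^2Y_\beta(0)\leq0.44\theta^2-0.6\theta^3\leq0.0351$, so $Y_\beta(0)\leq0.006$. Put $t=|s-\ell|/\ell$, and note that $f(1+t)/t^2$ is decreasing. If $t\leq1$, we get $Y_\beta(s)\leq0.006\,t^2\leq0.02f(1+t)$. If $t>1$, then $s>\ell$ and $(s-\ell)^2\leq2\ell s\,f(1+t)$, while $2\ell s(1.65-2\ell-s)/15\leq0.55^3/15<0.02$. In both cases $Y_\beta(s)\leq0.02f(1+t)$.

For $s=|w|$ we have $t\leq|v(Rx)-v(x)|/\ell$. This is at most $\lambda=r\theta/\ell$ times the mean of the operator norm $\|A-I\|$ along the arc from $x$ to $Rx$. Finally
\[
f(1+\lambda\|A-I\|)\leq\lambda^2f(1+\|A-I\|)\leq\lambda^2F(A),
\]
and $1\leq\lambda^2\leq1.05$. We conclude by Jensen's inequality.
\end{proof}

For $\beta\geq0$ the coefficient $p_\beta$ is non-positive when $\theta\geq\pi/2$. Thus, for all $r\in(r_0,\varrho)$,
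\begin{equation}\label{eq:chord}
\av_r\mathcal C_\beta\leq\big(\kappa\,(p_\beta)_++\epsilon\big)\av_rF,\qquad\beta\geq0.
\end{equation}
The function $\kappa p_0$ increases on $[0,\pi/4]$. It is less than $0.091$ at $0.7$ and less than $0.101$ at $\pi/4$, so
\begin{equation}\label{eq:small}
\kappa p_0+\epsilon\leq0.112\qquad\text{for }0\leq\theta\leq\pi/4.
\end{equation}

\subsection{The area term in the plane}

\begin{lemma}\label{l:area}
If $n=1$, then $\displaystyle\av_r\mathcal A_0\leq\frac{\sin\theta}{2\pi}\int_{B_r}F$.
\end{lemma}

\begin{proof}
Let $(Z_1,Z_2)$ be uniformly distributed on the sphere of radius $r$ in $\C^2$. For $|\tau|\leq\sin\theta$ set $\zeta=\cos\theta+i\tau$ and $Z^\tau=\zeta Z_1+\sqrt{1-|\zeta|^2}\,Z_2$. Both $Z_1$ and $Z^\tau$ are uniformly distributed on $B_r$. We claim that, for $u_1,u_2\in C^2(B_r)$,
\begin{multline}\label{eq:identity}
\av_r\omega\big(\nabla u_1(x),\nabla u_2(e^{i\theta}x)-\nabla u_2(e^{-i\theta}x)\big)\\
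=\frac{r^2}{2}\int_{-\sin\theta}^{\sin\theta}\mathbb E\tr\big(D^2u_1(Z_1)\,J\,D^2u_2(Z^\tau)\,J^{-1}\big)\,d\tau.
\end{multline}
By scaling (with $\theta$ fixed) and density, it suffices to take $r=1$, $u_1=e^{\la\xi,x\ra}$ and $u_2=e^{\la\eta,x\ra}$. The average of $e^{\la\xi,x\ra}$ over the unit sphere of $\R^j$ is $G_j(|\xi|^2)$, where
\[
G_2(s)=\sum_{l\geq0}\frac{s^l}{4^l\,l!\,l!},\qquad G_4(s)=\sum_{l\geq0}\frac{s^l}{4^l\,l!\,(l+1)!}=4G_2'(s).
\]
Let $s(\tau)=|\xi|^2+|\eta|^2+2\cos\theta\la\xi,\eta\ra+2\tau\omega(\xi,\eta)$. The two sides of \eqref{eq:identity} are
\[
\omega(\xi,\eta)\Big[G_2(s(\tau))\Big]_{\tau=-\sin\theta}^{\tau=\sin\theta}\qquad\text{and}\qquad\frac12\,\omega(\xi,\eta)^2\int_{-\sin\theta}^{\sin\theta}G_4(s(\tau))\,d\tau,
\]
and they are equal.

We apply \eqref{eq:identity} with $\nabla u_1=\nabla u_2=v$. Its left hand side is then $-4\av_r\mathcal A_0$. A product of positive definite matrices $A_1A_2$ has positive eigenvalues, so $\tr A_1A_2\geq2+\log\det A_1A_2$. Equivalently,
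\[
\tr\big((A_1-I)(A_2-I)\big)\geq-F(A_1)-F(A_2).
\]
Taking $A_1=A(Z_1)$ and $A_2=JA(Z^\tau)J^{-1}$, we see that the right hand side of \eqref{eq:identity} is at least $-\frac2\pi\sin\theta\int_{B_r}F$.
\end{proof}

\section{The sharp isodiametric inequality}\label{s:main}

\subsection{The first Heisenberg group}

\begin{prop}\label{p:one}
If $n=1$, then $\int H\leq\int_Bh$. If equality holds, $D$ is a disc of radius $1$.
\end{prop}

\begin{proof}
We prove \eqref{eq:goal} with $\varrho=1$, $V=0$ and $W=\int_Bh$. By Lemma~\ref{l:area} and Fubini's theorem,
\[
\int_{B\setminus B_{r_0}}\mathcal A_0\leq\int_B(h-h_*)F,\qquad\text{where}\quad h_*(r)=h(r)-\int_r^1s\sin\theta(s)\,ds.
\]
In view of \eqref{eq:parts}, \eqref{eq:expansion} and \eqref{eq:chord}, it suffices to check that $\kappa\,(p_0)_++\epsilon\leq h_*$.

By \eqref{eq:hprime}, $h_*'=-\cos\theta\,h'$. Thus $h_*$ increases with $\theta$ up to $\theta=\pi/2$, and then decreases to $0$. This settles the range $\theta\geq\pi/2$. At $\theta=0$, an integration by parts gives
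\[
h_*=\int_0^\pi\frac{(\vp-\sin\vp)\sin\vp}{\vp^2}\,d\vp-\frac1\pi=\Si(\pi)-\Si(2\pi)-\frac1\pi=0.1154\ldots
\]
With \eqref{eq:small}, this settles the range $\theta\leq\pi/4$. At $\theta=\pi/4$ we have $h<0.2971$. Hence, on $[\pi/4,\pi/2]$,
\[
h_*\geq0.1154+(1/\pi-0.2971)/\sqrt2>0.13.
\]
Put $u=\cos\theta\in[0,1]$. Then $\vp\geq\pi/2+u$, $\sqrt{(1-u)/(1+u)}\leq1-0.8u$ and $u^3\geq u^2-u/4$. Therefore
\[
\kappa p_0\leq\frac{(5+u)\,u\,(1-0.8u)}{3(\pi/2+u)^2}\leq\frac{5.2u-3.8u^2}{3(\pi/2+u)^2}<0.13,
\]
the last step being a quadratic inequality with negative discriminant.

We now apply Lemma~\ref{l:brenier} with $S=D$. Equality forces $K=1$, that is $|D|=\pi$. Then $D$ is a disc, by the equality case of the Euclidean isodiametric inequality.
\end{proof}

\subsection{The central region}
For $n\geq2$ we replace Lemma~\ref{l:area} with the convexity of a potential. Set
\[
(C,\beta)=\big(\tfrac49,\,-0.12\big)\quad\text{if }n=2,\qquad(C,\beta)=\big(\tfrac\pi2-1,\,0.13\big)\quad\text{if }n\geq3,
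\]
and let $q(x)=h_1+C(|x|^2-r_1^2)$ and $V=\max\{q,0\}$. Notice that $V=q$ for $|x|\geq r_0$.

\begin{prop}\label{p:core}
If $n\geq2$, then $\int_{\R^m}(H-V)_+\leq\int_{B_{r_1}}(h-V)$. If equality holds, then $|\{H>V\}|=|B_{r_1}|$.
\end{prop}

\begin{proof}
The function $b=h-V$ is radially non-increasing and vanishes at $r_1$. As $\{H>V\}\subseteq D$, it suffices to prove \eqref{eq:goal} with $\varrho=r_1$ and $W=\int_{B_{r_1}}b$.

\emph{Step 1: the area term.} In both cases $\beta+\sqrt{1+\beta^2}\leq2C$. For any vectors $v,v'$,
\[
\tfrac\beta4|v'-v|^2-\tfrac12\omega(v,v')=\tfrac\beta4(|v|^2+|v'|^2)-\tfrac12\la(\beta+J)v,v'\ra\leq\tfrac C2(|v|^2+|v'|^2).
\]
Hence $\av_r\mathcal A_\beta\leq C\av_r|v|^2$. On the other hand, $V(Tx)-V(x)-\la\nabla V,v\ra$ is non-negative a.e., and is at least $C|v|^2$ for $|x|>r_0$. By \eqref{eq:parts} and \eqref{eq:expansion}, it remains to prove
\begin{equation}\label{eq:coregoal}
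\int_{B_{r_1}\setminus B_{r_0}}\mathcal C_\beta\leq\int_{B_{r_1}}bF.
\end{equation}

\emph{Step 2: the case $n\geq3$.} By \eqref{eq:chord} it suffices that $\kappa p_\beta+\epsilon\leq b$. For $\theta<0.7$ this follows from \eqref{eq:small}, since $b>0.16$ there. In general, let $t=\pi/2-\theta$ and $u=\cos\theta=\sin t$. Then
\begin{align*}
\vp^2b&=1-\cos t+\big(1+\tfrac{4C}\pi\big)t-2C\sin t+\tfrac{4C}{\pi^2}t^2\geq0.585u+0.731u^2,\\
\vp^2\kappa p_\beta&\leq\frac{5+u}{3(1+u)}\Big(u-\frac{u^3}{2}-0.13(1-u^2)\Big).
\end{align*}
It follows that
\[
3(1+u)\vp^2(b-\kappa p_\beta)\geq0.65-3.115u+2.298u^2+4.563u^3.
\]
This polynomial is convex for $u\geq0$. Its tangent at $u=0.34$ lies above $0.02$ for $u\geq0$, so it is positive.

\emph{Step 3: the case $n=2$.} Now $p=p_\beta$ is positive at $r_1$, where $b$ vanishes, and circular arcs are not sufficient. We use in addition paths which enter the ball. Let $P(\theta)\geq0$ be the step function given in Table~\ref{tab}. We write $p\leq(p-P)_++P$, and estimate the first part by \eqref{eq:arc}. For the second part, which occurs only for $\theta\geq0.5$, we apply Lemma~\ref{l:path} to the arc length parametrization of the double logarithmic spiral
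\[
t\mapsto\exp\Big(-\frac{\theta/2-|t|}{\sqrt3}\Big)\,e^{i(t+\theta/2)}x,\qquad|t|\leq\theta/2.
\]
For $t>0$ its tangent makes the angle $\alpha=t-\pi/6$ with $e$, and $\alpha$ is odd. Its length element is $2|ds|$, where $s$ is the distance from the origin.

We always have $|\alpha|\leq\pi/6$, so $2k(\alpha)\leq2.89$. The function $d\log r/d\theta=1/\vp-\frac12\tan\frac\theta2$ is decreasing, and is less than $1/(2\sqrt3)$ for $\theta\geq0.3$. Hence a spiral can meet the sphere of radius $r(\vartheta)$, with $\vartheta\geq0.3$, only for $|t|\geq\vartheta/2$. There $|\alpha|\leq\max\{\pi/6-\vartheta/2,\pi/12\}$. This gives $2k(\alpha)\leq2.44$ for $\vartheta\geq0.3$, and $2k(\alpha)\leq2.23$ for $\vartheta\geq0.5$. For the same reason, all the spirals stay at distance at least $r_1e^{-\pi/(4\sqrt3)}>0.57$ from the origin.

Let $\Lambda(s)$ be the bound just found for $2k(\alpha)$ on $\partial B_s$, with $\Lambda(s)=0$ for $s<0.57$. Averaging Lemma~\ref{l:path} yields, for $\theta\geq0.5$,
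\[
\av_r\big(|w|-\la w,e\ra\big)\leq\int_0^r\Lambda(s)\av_sF\,ds.
\]
We multiply by $P$ and integrate in polar coordinates on $\R^4$. By Fubini's theorem and Lemma~\ref{l:remainder}, inequality \eqref{eq:coregoal} follows from
\begin{equation}\label{eq:budget}
\kappa\,(p-P)_++\epsilon\leq b-\frac{\Lambda M}{r^3},\qquad M(r)=\int_r^{r_1}P(\theta(s))\,s^3\,ds,
\end{equation}
where the left hand side is to be read as $0$ for $r<r_0$.

On each interval $[\theta_-,\theta_+]$ of the table, $P$ and $\Lambda$ are constant, and $M=M_0-Pr^4/4$ with $M_0>0$. As $b$ is concave in $r^2$ by \eqref{eq:hprime}, the right hand side of \eqref{eq:budget} is concave in $r^2$, and attains its minimum at an endpoint. On the left hand side, $\kappa\leq\kappa(\theta_+)$. Moreover $p$ is a concave function of $\ell$, whose derivative at $\theta=0.5$ lies in $(-0.01,0)$. So $p$ decreases for $\theta\geq0.5$, and $p\leq0.36$ everywhere. The last two columns of the table now prove \eqref{eq:budget} for $r>r_0$. On $[0.57,r_0]$ the right hand side is again concave in $r^2$, and it exceeds $0.03$ at both endpoints. For $r<0.57$ it equals $b\geq0$.
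\end{proof}

\begin{table}[ht]
\footnotesize
\setlength{\tabcolsep}{4pt}
\begin{tabular}{c|cc|ccc|cc|cc}
$[\theta_-,\theta_+]$&$P$&$\Lambda$&$r(\theta_-)$&$b(\theta_-)$&$M(\theta_-)$&$\max p$&$\kappa(\theta_+)$&l.h.s.\ $\leq$&r.h.s.\ $\geq$\\ \hline
$[1.4,\pi/2]$&0.17&2.23&0.8783&0.0353&0.00264&0.1655&1.0611&0&0\\
$[1.2,1.4]$&0.22&2.23&0.8501&0.0754&0.00664&0.2443&0.8335&0.0203&0.0266\\
$[1.0,1.2]$&0.22&2.23&0.8195&0.1138&0.01056&0.2995&0.6299&0.0501&0.0512\\
$[0.7,1.0]$&0.20&2.23&0.7694&0.1672&0.01559&0.3450&0.4712&0.0684&0.0710\\
$[0.5,0.7]$&0.12&2.23&0.7335&0.1995&0.01742&0.3540&0.2873&0.0883&0.0908\\
$[0.3,0.5]$&0&2.44&0.6959&0.2289&0.01742&0.3600&0.1894&0.0892&0.0917\\
$[0,0.3]$&0&2.89&0.6366&0.2670&0.01742&0.3600&0.1056&0.0591&0.0718
\end{tabular}
\medskip
\caption{The two sides of \eqref{eq:budget}. The entries for $r$ and $b$ are lower bounds, and those for $M$, $p$ and $\kappa$ are upper bounds.}\label{tab}
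\end{table}

\subsection{The outer shell}
Let $\Omega$ be the convex hull of $D$. Define $\hat z^\pm$ and $\hat H$ on $\Omega$ as $z^\pm$ and $H$, starting from the Euclidean convex hull of $E$. They are bounded on $\Omega$ and continuous in its interior, where $\hat H>0$. Also, $\hat H\geq H$. For $0<\vp\leq\pi/2$ we have
\begin{equation}\label{eq:hull}
\hat z^+(x)-\hat z^-(y)\leq\frac1\vp-\frac{\cot\vp}{4}|x-y|^2-\frac12\omega(x,y),\qquad\forall x,y\in\Omega.
\end{equation}
Indeed, this holds for $z^\pm$ by \eqref{eq:parabola}, and the right hand side is concave in each variable.

For a convex body $S\subset\R^m$ define $\rho(S),\sigma(S)>0$ by
\[
|S|=\rho(S)^m|B|,\qquad\sigma(S)^2=\frac{m+2}{m|S|}\min_{o\in\R^m}\int_S|x-o|^2\,dx.
\]
Then $\sigma(S)\geq\rho(S)$, with equality only for balls. The \emph{cone measure} with vertex $o\in S$ is the probability measure on $\partial S$ given by $d\mu_o=\la x-o,\mathbf n\ra\,d\Sigma/(m|S|)$. Here $\mathbf n$ is the outer normal and $\Sigma$ is the surface measure.

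We use the following form of the Blaschke--Santal\'o inequality \cite{Lutwak}, see also \cite{Lehec}. If $U,U'\subset\R^m$ are star bodies, $U$ has its barycenter at the origin, and $\la u,u'\ra\leq\lambda$ on $U\times U'$, then $|U||U'|\leq\lambda^m|B|^2$.

\begin{lemma}\label{l:layer}
Let $S$ be a convex body contained in the interior of $\Omega$, and let $0<\vp\leq\pi/2$. There exists $o\in S$ such that
\[
\int_{\partial S}\hat H\,d\mu_o\leq\frac1\vp-\frac{\rho(S)^2+\sigma(S)^2\cos\vp}{2\sin\vp}.
\]
\end{lemma}

\begin{proof}
Write $\rho=\rho(S)$. For $o\in S$ define
\[
g_o^\pm(x)=\sin\vp\Big(\frac1\vp\mp\big(2\hat z^\pm(x)-\omega(o,x)\big)\Big)-\frac{\cos\vp}{2}|x-o|^2.
\]
With $\theta=\pi-\vp$, inequality \eqref{eq:hull} becomes $\la e^{i\theta}(x-o),y-o\ra\leq g_o^+(x)+g_o^-(y)$.

Consider the map which sends $o$ to the barycenter of the measure $\exp(-(m+1)g_o^+/\rho^2)\,\mu_o$. It is continuous from $S$ to $S$, so by Brouwer's theorem it has a fixed point, which we take as $o$. This point is interior, because $\mu_o$ gives no mass to a supporting hyperplane through $o$. The star bodies
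\[
U^\pm=\big\{t\exp(-g_o^\pm(x)/\rho^2)\,(x-o):x\in\partial S,\ 0\leq t\leq1\big\}
\]
have volume $|S|\int\exp(-mg_o^\pm/\rho^2)\,d\mu_o$. By the choice of $o$, the barycenter of $U^+$ is the origin.

Since $s\leq\rho^2\exp(s/\rho^2-1)$ for all real $s$, we have $\la e^{i\theta}u,u'\ra\leq\rho^2\exp(-1)$ on $U^+\times U^-$. Hence $|U^+||U^-|\leq\exp(-m)|S|^2$. By Jensen's inequality,
\[
\rho^2\leq\int(g_o^++g_o^-)\,d\mu_o=2\sin\vp\Big(\frac1\vp-\int\hat H\,d\mu_o\Big)-\cos\vp\int|x-o|^2\,d\mu_o.
\]
The last integral equals $\frac{m+2}{m|S|}\int_S|x-o|^2\,dx$, which is at least $\sigma(S)^2$.
\end{proof}

\begin{prop}\label{p:shell}
Let $\rho=\rho(\Omega)$ and $\sigma=\sigma(\Omega)$. There is a translate $S\subset\Omega$ of $r_1\Omega$ such that, with $\vp=\vp(r)$ as in \eqref{eq:param},
\[
\int_{\Omega\setminus S}\hat H\leq m|\Omega|\int_{r_1}^1\Big(\frac1\vp-\frac{\rho^2r^2}{2}\cot\frac\vp2-\frac{(\sigma^2-\rho^2)r^2}{2}\cot\vp\Big)r^{m-1}\,dr.
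\]
\end{prop}

\begin{proof}
Each term is integrable, as $dr/d\vp=O(\vp)$. By compactness, it is enough to prove the statement with $\Omega$ replaced by a homothetic copy $\Omega'$ contained in its interior.

Let $\Xi(r)$ be the maximum of $\int_S\hat H$ over all translates $S\subseteq\Omega'$ of $r\Omega'$. This function is continuous, since such a set can be shrunk about one of its points, or enlarged to $(1-\lambda)S+\lambda\Omega'$. Fix $r\in(r_1,1)$ and a maximizer $S$. Let $o$ be given by Lemma~\ref{l:layer} with $\vp=\vp(r)$. Using $o+\frac sr(S-o)$ as a competitor for $\Xi(s)$, we find
\[
\limsup_{s\uparrow r}\frac{\Xi(r)-\Xi(s)}{r-s}\leq mr^{m-1}|\Omega'|\int_{\partial S}\hat H\,d\mu_o.
\]
We insert the bound of Lemma~\ref{l:layer}, in which $\rho(S)=r\rho(\Omega')$ and $\sigma(S)=r\sigma(\Omega')$, and integrate. The result follows, because $\Xi(1)-\Xi(r_1)=\int_{\Omega'\setminus S}\hat H$ for a maximizer $S$ at $r_1$.
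\end{proof}

The gain $\sigma^2-\rho^2$ in the shell outweighs the loss due to the potential, by the next lemma.

\begin{lemma}\label{l:gain}
If $n\geq2$, then $\displaystyle\Theta:=\frac12\int_{r_1}^1r^{m+1}\cot\vp\,dr-\frac{Cr_1^{m+2}}{m+2}>0$.
\end{lemma}

\begin{proof}
We must show that $C<C_m:=\frac{m+2}{2r_1}\int_{r_1}^1(r/r_1)^{m+1}\cot\vp\,dr$. As $C_m$ increases with $m$, it suffices to treat $m=4$ and $m=6$. Put $t=2\vp/\pi$. We have $\vp\cot\vp=1-\sum_{j\geq1}c_jt^{2j}$, with $c_j>0$, $\sum c_j=1$ and $c_1=\pi^2/12$. Hence $\vp\cot\vp\geq(1-t^2)(1+0.17t^2)$. Moreover $r\geq1-\vp^2/24$ and $-dr/d\vp\geq\frac\vp{12}(1-\vp^2/40)$. Thus
\[
C_m\geq\frac{(m+2)\pi}{48\,r_1^{m+2}}\int_0^1(1-t^2)(1+0.17t^2)(1-a_mt^2)\,dt,
\]
with $a_4=0.58$ and $a_6=0.79$. This gives $C_4>0.447>\frac49$ and $C_6>0.69>\frac\pi2-1$.
\end{proof}

\subsection{Proof of the inequality}

\begin{proof}[Proof of Theorem~\ref{t:a}]
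Taking the closure and dilating, we may assume that $E$ is compact, with $|E|>0$ and $\diam E=2$. Recall that $|E|\leq\int H$ and $|E_0|=\int_Bh$.

\emph{Part 1: the inequality.} For $n=1$ this is Proposition~\ref{p:one}. Let $n\geq2$ and let $S$ be as in Proposition~\ref{p:shell}. After a left translation, the barycenter of $S$ is the origin. By Proposition~\ref{p:core}, and since $V-q$ is non-negative and supported in $B_{r_1}$,
\begin{equation}\label{eq:center}
\int_SH\leq\int(H-V)_++\int_SV\leq\int_{B_{r_1}}h+\int_Sq-\int_{B_{r_1}}q.
\end{equation}
Here $\int_Sq=|B|\rho^mr_1^m\big(h_1-Cr_1^2+\frac{m}{m+2}Cr_1^2\sigma^2\big)$. Let $L=\int_{r_1}^1r^{m+1}\cot\frac\vp2\,dr$. By \eqref{eq:hprime} and an integration by parts,
\[
m\int_{r_1}^1\frac{r^{m-1}}{\vp}\,dr+r_1^mh_1=\frac{m+2}{2}L.
\]
Set $\Theta'=L/2-Cr_1^{m+2}/(m+2)$, so that $\Theta'>\Theta>0$ by Lemma~\ref{l:gain}. Adding \eqref{eq:center} to the estimate of Proposition~\ref{p:shell}, we obtain
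\[
\frac{|E|-|E_0|}{|B|}\leq\Theta'\big((m+2)\rho^m-m\rho^{m+2}-2\big)-m\Theta\rho^m(\sigma^2-\rho^2).
\]
Both terms are non-positive, which proves \eqref{eq:main}. They both vanish only if $\rho=\sigma=1$.

\emph{Part 2: the equality case.} Suppose $|E|=|E_0|$. We first show that $D$ is a ball of radius $1$. For $n=1$ this is in Proposition~\ref{p:one}. For $n\geq2$, Part 1 shows that $\Omega$ is such a ball, and that $H=\hat H>0$ a.e.\ on $\Omega\setminus S$. By equality in \eqref{eq:center}, the set $\{H>V\}$ is contained in $S$ up to a null set, and has measure $|B_{r_1}|=|S|$. Thus $H>0$ a.e.\ on $\Omega$, and $D=\Omega$.

After a left translation $D=B$. Since $\int H=\int_Bc(x,Rx)\,dx$, inequality \eqref{eq:constraint} forces
\[
z^+(x)-z^-(Rx)=c(x,Rx)=h(x)
\]
on a set $X\subseteq B$ of full measure. In particular $H=1/\pi$ a.e.\ on $B_{r_0}$. For $x,x'\in X$, the function $u=z^+-h/2$ satisfies $u(x')-u(x)\leq\Gamma(x',Rx)$. By Lemma~\ref{l:model}, this is $O(|x-x'|^2)$, locally uniformly in the connected set $\{r_0<|x|<1\}$. Hence $u$ is a.e.\ constant there, and after a vertical translation $z^\pm=\pm h/2$ a.e.\ on that set. Finally, $|E|=\int H$ implies that almost every vertical section of $E$ is a segment.
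\end{proof}

\section{Applications to the Hausdorff measure and its sub-Laplacian}\label{s:appl}

\subsection{Splitting a multiple frequency}
Let $n\geq2$, and write $\omega=\omega_1+\dots+\omega_n$ according to the complex coordinates. For $|t|<1$, let $\He^n_t$ be the group obtained by replacing $\omega$ with $\omega+t\omega'$, where $\omega'=\omega_1-\omega_2$. Let $I(t)$ be the supremum of the volumes of its subsets of diameter at most $2$. Exchanging two coordinates shows that $I$ is even, and $I(0)=\int_Bh$ by Theorem~\ref{t:a}.

The flat faces of $E_0$ are joined by geodesics which project to full circles, and these circles can lie in any complex direction. When $t\neq0$ the most favorable direction can be selected, and this produces a gain of order $|t|$.

\begin{prop}\label{p:corner}
We have $\displaystyle\liminf_{t\to0}\frac{I(t)-I(0)}{|t|}>0$.
\end{prop}

\begin{proof}
We take $t>0$. The closed ball of radius $2$ in $\He_t^n$ has the form $\{|\xi|\leq2,\ |z|\leq\Phi^t(\xi)\}$, with $\Phi^t$ even. Indeed, the curves from $0$ to $\xi$ of length at most $2$ form a convex set, and replacing $\gamma(s)$ with $\xi-\gamma(1-s)$ changes the sign of $z$. Put
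\[
c_t(x,y)=\Phi^t(x-y)-\tfrac12(\omega+t\omega')(x,y),\qquad\chi(u)=\frac{|u_1|^2-|u_2|^2}{|u|^2},\qquad\chi(0)=1.
\]
On the line $\C u$ we have $\omega'=\chi(u)\omega$. Using an arc in the complex line of $\xi=x-y$, we get
\begin{equation}\label{eq:lower1}
c_t(x,y)\geq c(x,y)+t\,a(x,y),\qquad a(x,y)=\chi(\xi)\Phi(|\xi|)-\tfrac12\omega'(x,y).
\end{equation}
More generally, let $\xi_u$ be the orthogonal projection of $\xi$ on a line $\C u$. We can add the linear motion from $0$ to $\xi-\xi_u$ to an arc in $\C u$ from $0$ to $\xi_u$, of length $(4-|\xi-\xi_u|^2)^{1/2}$. Since $\Phi(0)=\Phi'(0)=1/\pi$, this gives, uniformly in $u\neq0$,
\begin{equation}\label{eq:lower2}
\pi\Phi^t(\xi)\geq1+t\chi(u)+|\xi_u|-O(t^2+|\xi|^2).
\end{equation}

Define a continuous function on $B$ by
\[
g(x)=\begin{cases}\frac1\pi\max\{\chi(x),\,1-\pi|x|\}&\text{if }|x|\leq r_0,\\ h(x)\chi(x)&\text{if }|x|\geq r_0.\end{cases}
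\]
As $\chi$ has zero average on spheres, $\int_Bg>0$. Fix $\delta>0$ and set $h_t=h+t(g-\delta)$. We claim that, for small $t$,
\begin{equation}\label{eq:claim}
\tfrac12\big(h_t(x)+h_t(y)\big)\leq c_t(x,y),\qquad\forall x,y\in B.
\end{equation}
Given the claim, the set $\{x\in B,\ |z|\leq h_t(x)/2\}$ has diameter at most $2$ in $\He^n_t$. Thus $I(t)\geq I(0)+t\int_B(g-\delta)$, and the proposition follows.

Suppose that \eqref{eq:claim} fails along a sequence $(x_j,y_j,t_j)\to(x,y,0)$. By \eqref{eq:lower1} and Lemma~\ref{l:model},
\begin{equation}\label{eq:failure}
\Gamma(x_j,y_j)=O(t_j),\qquad\limsup a(x_j,y_j)\leq\tfrac12\big(g(x)+g(y)\big)-\delta.
\end{equation}
In particular $\Gamma(x,y)=0$. If $x\neq y$, then $|x|,|y|>r_0$ and $y\in\C x$. So $a(x_j,y_j)$ tends to $\chi(x)c(x,y)=\frac12(g(x)+g(y))$, against \eqref{eq:failure}. Hence $x=y$, and $|x|\leq r_0$. Let $\xi_j=x_j-y_j$. Up to a subsequence, one of the following cases occurs.

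\emph{Case 1: $|\xi_j|/t_j\to\infty$ and $\xi_j/|\xi_j|\to\eta$.} Since $h\leq1/\pi$,
\[
\Gamma(x_j,y_j)\geq|\xi_j|\big(\tfrac1\pi-\tfrac12|\omega(x,\eta)|+o(1)\big).
\]
By \eqref{eq:failure}, $|\omega(x,\eta)|\geq r_0$. This forces $|x|=r_0$ and $\eta\in\C x$. Then $a(x_j,y_j)\to\chi(x)/\pi=g(x)$, again contradicting \eqref{eq:failure}.

\emph{Case 2: $|\xi_j|=O(t_j)$.} By \eqref{eq:lower2}, uniformly in $u\neq0$,
\[
\pi c_{t_j}(x_j,y_j)-1\geq t_j\chi(u)+|(\xi_j)_u|-\tfrac\pi2|\omega(x,\xi_j)|-o(t_j).
\]
If $x\neq0$, the choice $u=x$ bounds the right hand side from below by $t_j\chi(x)-o(t_j)$. Next, choose $u=(1,0,\dots,0)$, and then $u$ with $\xi_j\in\C u$. Averaging these two inequalities with weights $1-\pi|x|/2$ and $\pi|x|/2$, we get the lower bound $t_j(1-\pi|x|)-o(t_j)$. Therefore $c_{t_j}(x_j,y_j)\geq1/\pi+t_jg(x)-o(t_j)$. So \eqref{eq:claim} holds at $(x_j,y_j,t_j)$ for large $j$, a contradiction.
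\end{proof}

\subsection{Contact manifolds}
We define $\Ha^Q$ through the sums $\sum_j(\diam E_j)^Q$, with no normalizing factor. A scalar product $G$ on $\R^{2n}$ defines a left-invariant sub-Riemannian distance on $\He^n$. Let $\mathcal I(G)$ be the maximal volume of a set of diameter $2$ for this distance. By \cite[Sec.\ 2.3]{Rigot}, the corresponding Hausdorff measure is $2^Q/\mathcal I(G)$ times the Lebesgue measure.

\begin{proof}[Proof of Theorem~\ref{t:b}]
If $\lambda^{-2}G\leq G'\leq\lambda^2G$, then $\lambda^{-Q}\leq\mathcal I(G')/\mathcal I(G)\leq\lambda^Q$. Thus $\mathcal I$ is locally Lipschitz. In a Darboux chart the distribution is that of $\He^n$, and the metric is a smooth family $G(p)$ of scalar products. Near a point $p_0$, the distance is bi-Lipschitz to the left-invariant one defined by $G(p_0)$, with constant tending to $1$ as the neighborhood shrinks. Hence
\begin{equation}\label{eq:density}
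d\Ha^Q=\frac{2^Q}{\mathcal I(G(p))}\,dx\,dz,
\end{equation}
in agreement with \cite{GJ}. This proves the first statement.

For $n\geq2$ and $|t|<1$, let
\[
G_t(x,x)=\frac{|x_1|^2}{1+t}+\frac{|x_2|^2}{1-t}+|x_3|^2+\dots+|x_n|^2.
\]
Rescaling $x_1$ and $x_2$ identifies this structure with $\He_t^n$, and gives $\mathcal I(G_t)=(1-t^2)I(t)$. We endow the contact distribution of $\He^n$ with the metric equal to $G_t$ at $(x,z)$, where $t=\frac12\sin(2\pi\operatorname{Re}x_1)$. It is real-analytic, and descends to the compact quotient by the lattice $\mathbb Z^{2n}\times\frac12\mathbb Z$. By Proposition~\ref{p:corner}, the density \eqref{eq:density} is not differentiable at any point of $\{\operatorname{Re}x_1=0\}$.
\end{proof}

\begin{rmk}
On a three-dimensional contact manifold with orthonormal frame $X_1,X_2$, formula \eqref{eq:density} and Theorem~\ref{t:a} determine $\Ha^4$ completely. It is $16/|E_0|=18.37\ldots$ times the volume that takes the value $1$ on $X_1,X_2,[X_1,X_2]$.
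\end{rmk}

\begin{proof}[Proof of Corollary~\ref{c:c}]
Write $\Ha^Q=e^U\mu$, with $\mu$ smooth and $U$ locally Lipschitz. The Hausdorff sub-Laplacian is $\Delta=\Delta_\mu+\nabla U$, where $\nabla$ is the horizontal gradient. It has locally bounded coefficients, and is symmetric and non-positive on $C_c^\infty(N)$. In the example above, $U$ depends only on $\operatorname{Re}x_1$ and is not $C^1$, so $\nabla U$ has no continuous representative. This proves the second statement.

For the first one we follow the classical argument, see \cite{Strichartz,FPR}. It suffices to show that every real $u\in L^2(N,\Ha^Q)$ with $\Delta^*u=u$ vanishes. The function $\tilde u=e^Uu$ satisfies $(\Delta_\mu-1)\tilde u=\dive_\mu(\tilde u\nabla U)$ in the sense of distributions, and $\tilde u\nabla U$ is a horizontal field in $L^2_{\mathrm{loc}}$. On a relatively compact open set, the Lax--Milgram theorem gives a solution with the same right hand side and with horizontal gradient in $L^2$. It differs from $\tilde u$ by a smooth function, by hypoellipticity \cite{Hormander}. Hence $\nabla u\in L^2_{\mathrm{loc}}$.

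Fix $p_0\in N$ and let $\psi_j=(1-d(p_0,\cdot)/j)_+$, which has compact support by completeness. Testing the equation with $\psi_j^2u$, we obtain
\[
\|\nabla(\psi_ju)\|^2+\|\psi_ju\|^2=\|u\nabla\psi_j\|^2\leq\|u\|^2/j^2.
\]
Letting $j\to\infty$ yields $u=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABB} A.~Agrachev, D.~Barilari, and U.~Boscain. On the Hausdorff volume in sub-Riemannian geometry. \emph{Calc. Var. Partial Differential Equations}, 43:355--388, 2012.

\bibitem{Brenier} Y.~Brenier. Polar factorization and monotone rearrangement of vector-valued functions. \emph{Comm. Pure Appl. Math.}, 44:375--417, 1991.

\bibitem{CKL1} W.-C. Chen, W.-T. Kao, and C.-K. Lien. The sharp isoperimetric inequality in the first Heisenberg group. arXiv:2610.07632, 2026.

\bibitem{CKL2} W.-C. Chen, W.-T. Kao, and C.-K. Lien. The isoperimetric inequality in higher-dimensional Heisenberg groups. arXiv:2610.03905, 2026.

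\bibitem{CE} D.~Cordero-Erausquin. Some applications of mass transport to Gaussian-type inequalities. \emph{Arch. Ration. Mech. Anal.}, 161:257--269, 2002.

\bibitem{Fathi} M.~Fathi. A sharp symmetrized form of Talagrand's transport-entropy inequality for the Gaussian measure. \emph{Electron. Commun. Probab.}, 23, 2018.

\bibitem{FMP} A.~Figalli, F.~Maggi, and A.~Pratelli. A mass transportation approach to quantitative isoperimetric inequalities. \emph{Invent. Math.}, 182:167--211, 2010.

\bibitem{FM} M.~Fradelizi and M.~Meyer. Some functional forms of Blaschke--Santal\'o inequality. \emph{Math. Z.}, 256:379--395, 2007.

\bibitem{FPR} V.~Franceschi, D.~Prandi, and L.~Rizzi. On the essential self-adjointness of singular sub-Laplacians. \emph{Potential Anal.}, 53:89--112, 2020.

\bibitem{GJ} R.~Ghezzi and F.~Jean. On measures in sub-Riemannian geometry. arXiv:1702.00241, 2017.

\bibitem{Hormander} L.~H\"ormander. Hypoelliptic second order differential equations. \emph{Acta Math.}, 119:147--171, 1967.

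\bibitem{Hu} Y.~Hu. It\^o--Wiener chaos expansion with exact residual and correlation, variance inequalities. \emph{J. Theoret. Probab.}, 10:835--848, 1997.

\bibitem{Lehec} J.~Lehec. A direct proof of the functional Santal\'o inequality. \emph{C. R. Math. Acad. Sci. Paris}, 347:55--58, 2009.

\bibitem{LRV} G.~P. Leonardi, S.~Rigot, and D.~Vittone. Isodiametric sets in the Heisenberg group. \emph{Rev. Mat. Iberoam.}, 28:999--1024, 2012.

\bibitem{Lutwak} E.~Lutwak. Extended affine surface area. \emph{Adv. Math.}, 85:39--68, 1991.

\bibitem{McCann} R.~J. McCann. A convexity principle for interacting gases. \emph{Adv. Math.}, 128:153--179, 1997.

\bibitem{Montgomery} R.~Montgomery. \emph{A tour of subriemannian geometries, their geodesics and applications}. Mathematical Surveys and Monographs 91. American Mathematical Society, 2002.

\bibitem{Rigot} S.~Rigot. Isodiametric inequality in Carnot groups. \emph{Ann. Acad. Sci. Fenn. Math.}, 36:245--260, 2011.

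\bibitem{Strichartz} R.~S. Strichartz. Sub-Riemannian geometry. \emph{J. Differential Geom.}, 24:221--263, 1986.

\end{thebibliography}

\end{document}
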